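# Positive Lyapunov exponents at all energies for skew-shifts below Herman's threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators whose potential is a trigonometric polynomial sampled along a skew-shift. For every coupling, however small, we prove that in all sufficiently high dimensions the Lyapunov exponent is bounded below at every energy and every frequency. For the standard two-dimensional model we prove positivity at every energy on an open set of frequencies and of couplings below Herman's threshold. Both results follow from a weak-∗ continuity theorem for the Lyapunov exponent as a function of the law of the phases. That theorem also gives continuity of the skew-shift exponent at every irrational frequency and every coupling.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. For $q\ge1$, let $\mathcal F_q$ be the set of real trigonometric polynomials $f(x)=\sum_{|j|\le q}c_je^{2\pi ijx}$ with $c_q\ne0$. A sequence of phases $\phi=(\phi_n)$ defines the operator $\psi\mapsto \psi_{n+1}+\psi_{n-1}+f(\phi_n)\psi_n$, with transfer matrices

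$$M_n(\phi)=A_{n-1}\cdots A_0,\qquad A_j=\begin{pmatrix}E-f(\phi_j)&-1\\1&0\end{pmatrix}.$$

For a shift-invariant probability measure $\mu$ on $\mathbb T^{\mathbb Z}$, put

$$L(\mu,f,E)=\lim_{n\to\infty}\frac1n\int\log\|M_n\|\,d\mu=\inf_n\frac1n\int\log\|M_n\|\,d\mu .$$

The $d$-dimensional skew-shift with frequency $\alpha$ generates the phases

$$\phi_n=\omega_0+n\omega_1+\dots+\binom n{d-1}\omega_{d-1}+\binom nd\alpha,\qquad \omega\in\mathbb T^d. \tag{1.1}$$

Let $\mu_{d,\alpha}$ be their law when $\omega$ is uniform, and write $L_{d,\alpha}(f,E)=L(\mu_{d,\alpha},f,E)$. The measure $\mu_{d,\alpha}$ depends continuously on $\alpha$ and is ergodic for irrational $\alpha$. The main example of $f$ is $f_\lambda(x)=2\lambda\cos2\pi x$.

For $d=1$ this is the almost Mathieu operator, whose exponent vanishes on the spectrum when $\alpha$ is irrational and $\lambda\le1$. For $d\ge2$ and irrational $\alpha$, it is conjectured that $L_{d,\alpha}(f_\lambda,E)>0$ for all $\lambda>0$ and all $E$; see [B3, Ch. 15] and [HLS2]. Krüger [K1] showed that the exponent of the potential $f(n^\rho)$ is an average of these exponents.

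### Previous results

* Herman's bound [H] gives $L_{d,\alpha}(f_\lambda,E)\ge\log\lambda$. This settles the case $\lambda>1$.
* For $d=2$, small $\lambda$ and suitable small $\alpha$, Bourgain [B1, B2] proved positivity outside a set of energies of small measure.
* For small $\lambda$ and $d$ large depending on $\lambda$, Krüger [K2] proved positivity on $\delta\le|E|\le2-\delta$, again outside a set of small measure. He removed this set for the sawtooth function, and suggested that this should also be possible for analytic $f$.
* Han, Lemm and Schlag [HLS1] obtained positivity below $\lambda=1$ for $d=2$ and the golden mean, conditionally on finite-size hypotheses.
* Results at all couplings are known for two other models with special algebraic structure. One is a potential derived from CMV matrices, at energies near $0$ [K3]. The other is the tangent potential [SW].
* Continuity of the exponent is known for Diophantine frequencies at large coupling; see [BGS] and, recently, [WPP].

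To my knowledge, positivity at all energies for the cosine model was not known for any $d$, any $\alpha$ and any $\lambda<1$.

### New results

Let $L_\infty(f,E)$ be the exponent of the Anderson model in which the phases are independent and uniform.

**Theorem 1.** *Let $f\in\mathcal F_q$ and $\lambda_0>0$. There are $d_0$ and $c>0$ such that*

$$L_{d,\alpha}(\lambda f,E)\ge c\qquad\text{for all } d\ge d_0,\ \alpha\in\mathbb T,\ \lambda\ge\lambda_0,\ E\in\mathbb R .$$

*Moreover, $\sup_{\alpha,E}|L_{d,\alpha}(f,E)-L_\infty(f,E)|\to0$ as $d\to\infty$.*

**Theorem 2.** *Put $\alpha_2=\frac12$, and $\alpha_d=0$ for $d\ge3$. For every $d\ge2$ there is $\delta_d>0$ such that*

$$L_{d,\alpha}(f_\lambda,E)\ge\delta_d\qquad\text{for all } |\alpha-\alpha_d|\le\delta_d,\ \lambda\ge1-\delta_d,\ E\in\mathbb R .$$

Both theorems rest on the next one. Let $\mathcal M$ be the set of shift-invariant probability measures on $\mathbb T^{\mathbb Z}$ that are also invariant under all maps $(\phi_n)\mapsto(\phi_n+x+ny)$. Give $\mathcal M$ the weak-∗ topology. It contains $\mu_{d,\alpha}$ for $d\ge2$.

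**Theorem 3.** *The function $L:\mathcal M\times\mathcal F_q\times\mathbb R\to[0,\infty)$ is continuous at every point $(\mu,f,E)$ at which either $\mu$ is ergodic or $|c_q|\ge1$.*

*In particular, for every $d\ge2$, the map $(\alpha,f,E)\mapsto L_{d,\alpha}(f,E)$ is jointly continuous at every point with $\alpha$ irrational.*

The last statement is the skew-shift analogue, for trigonometric polynomials, of the Bourgain–Jitomirskaya theorem [BJ].

Finally, let $\rho>1$ be a non-integer and $r=\lfloor\rho\rfloor$. By [K1, Cor. 5.2], the upper Lyapunov exponent of the potential $2\lambda\cos2\pi n^\rho$ equals, for almost every $E$,

$$\mathcal L_r(\lambda,E)=\int_0^1L_{r,\alpha}(f_\lambda,E)\,d\alpha .$$

For small $\lambda$ and $1<\rho<2$, positivity for most energies was proved in [B1]; see also [LS].

**Theorem 4.** *For all $r\ge1$ and $\lambda>0$, the function $\mathcal L_r(\lambda,\cdot)$ is continuous, and its zero set has Lebesgue measure zero. The zero set is empty if $r$ is large depending on $\lambda$, or if $r\ge2$ and $\lambda\ge1-\delta_r$.*

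These results do not settle the full conjecture. In Theorem 1 the dimension $d_0$ depends on $\lambda_0$, and in Theorem 2 the number $\delta_d$ is not computed.

### Method

Following Herman [H], Sorets–Spencer [SS] and Avila [A], we add an imaginary part $\varepsilon$ to the phases. Along a convergent sequence of data the exponent can only drop below its value at the limit. Call the drop $D(\varepsilon)$. It vanishes for large $\varepsilon$, by uniform hyperbolicity.

The drop is bounded by the sum, over all scales, of certain large deviation probabilities. The main new estimate, Proposition 3.2, lets us bound that sum by the drop itself. If $D(\varepsilon)=0$, the two bounds give $D(\varepsilon')\le\frac12D(\varepsilon')$ for all $\varepsilon'$ within a fixed distance of $\varepsilon$. So $D=0$ propagates down to the real axis. No rate of equidistribution is used.

## 2. Subharmonic functions

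Write $\mathbb D(a,r)$ for the disc with centre $a$ and radius $r$. In Sections 2 and 3, constants $C$ depend only on the bound $B$ and on any indicated subscripts.

**Lemma 2.1.** *There is an absolute constant $\theta\in(0,\frac12]$ with the following property. If $v$ is continuous and subharmonic on $\mathbb D(0,8)$ and $|v|\le B$, then*

*(a) $\int_0^1|v(x+h)-v(x)|\,dx\le C|h|^{1/2}$ for all complex $h$ with $|h|\le1$;*

*(b) $\|v\|_{L^p[0,1]}\le C_p\|v\|_{L^1[0,1]}^{\theta}$ for all $1\le p<\infty$.*

*Proof.* (a) The Riesz representation gives $v(z)=\int_{\mathbb D(0,4)}\log|z-\zeta|\,d\nu(\zeta)+g(z)$. Here $\nu$ has mass at most $C$, and $|\nabla g|\le C$ on $\mathbb D(0,3)$. Now integrate the inequality

$$\big|\log|x+h-\zeta|-\log|x-\zeta|\big|\le|h|^{1/2}\big(|x+h-\zeta|^{-1/2}+|x-\zeta|^{-1/2}\big).$$

(b) We use the following weak Harnack inequality. If $a$ is real and $w\ge0$ is superharmonic on $\mathbb D(a,4r)$, then

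$$\Big(\frac1r\int_{a-r}^{a+r}w^p\,dx\Big)^{1/p}\le \Gamma_p\inf_{\mathbb D(a,r)}w, \tag{2.1}$$

where $\Gamma_p>1$ depends only on $p$.

To see this, take $a=0$ and $r=1$. By the Riesz decomposition and Minkowski's inequality, it suffices to treat positive harmonic functions and the Green functions of $\mathbb D(0,4)$. Harnack's inequality handles the former, and also the Green functions with pole outside $\mathbb D(0,2)$. The remaining Green functions are uniformly bounded below on $\mathbb D(0,1)$ and uniformly bounded in $L^p[-1,1]$.

Let $\delta=\|v\|_{L^1[0,1]}$. We may assume $0<\delta\le1$. Fix $a\in[0,1]$ and put $m(r)=\sup_{\mathbb D(a,r)}v$. For $\sqrt\delta\le r\le1$, the interval $[a-r,a+r]\cap[0,1]$ has length at least $r$, so the mean of $|v|$ on it is at most $\sqrt\delta$. Applying (2.1) with $p=1$ to $m(4r)-v$ gives $m(4r)-\sqrt\delta\le \Gamma_1(m(4r)-m(r))$. Equivalently,

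$$m(r)-\sqrt\delta\le(1-1/\Gamma_1)\big(m(4r)-\sqrt\delta\big).$$

Choose $\theta\le\frac12$ with $1-1/\Gamma_1\le4^{-2\theta}$, and take $r=4^{-j}\in[\sqrt\delta,4\sqrt\delta)$. Iteration gives $m(4r)\le\sqrt\delta+Br^{2\theta}\le m_*:=C\delta^\theta$. Also $m(r)\ge-\sqrt\delta$. Applying (2.1) to $m_*-v$ now yields $\int_{a-r}^{a+r}|v|^p\le C_p\,r\,\delta^{\theta p}$. Sum over $O(1/r)$ centres $a$. ∎

The next lemma is a local $L^p$ form of the splitting lemma of Bourgain, Goldstein and Schlag [BGS]. What matters for us is that $\sigma=\theta^2$ does not depend on $p$.

**Lemma 2.2.** *If $v(x,s)$ is continuous and separately subharmonic on $\mathbb D(0,8)^2$ and $|v|\le B$, then $\|v\|_{L^p([0,1]^2)}\le C_p\|v\|^\sigma_{L^1([0,1]^2)}$.*

*Proof.* Put $h(s)=\int_0^1|v(x,s)|\,dx$. Minkowski's inequality, Lemma 2.1(b) in $s$, and Jensen's inequality give $\|h\|_p\le C_p\|v\|_1^\theta$. Lemma 2.1(b) in $x$ gives $\|v\|_p\le C_p\|h^\theta\|_p\le C_p\|h\|_p^\theta$. ∎

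## 3. Estimates for one process

Fix $(\mu,f,E)\in\mathcal M\times\mathcal F_q\times\mathbb R$ and $\varepsilon_1>0$. Choose $B\ge1$ such that the one-step matrices have norm at most $e^B$ whenever $|\operatorname{Im}\phi_j|\le\varepsilon_1+16$. All estimates in this section are uniform in $\mu$ and in the *height* $\varepsilon\in[0,\varepsilon_1]$.

Give $\mathbb T^{\mathbb Z}\times\mathbb T\times[0,1)$ the probability measure $\mathbb P=\mu\times dx\times dy$. It is preserved by $T(\phi,x,y)=(S\phi,x+y,y)$, where $S$ is the shift. Define

$$X_n^\varepsilon=\frac1n\log\big\|M_n\big((\phi_j+x+jy+i\varepsilon)_j\big)\big\|,\qquad L_n(\varepsilon)=\mathbb EX_n^\varepsilon,\qquad L(\varepsilon)=\inf_nL_n(\varepsilon).$$

We omit $\varepsilon$ when it is fixed. We have $0\le X_n\le B$, and $nX_n$ is subadditive over $T$. Hence $L_n\to L$, and $L_{2n}\le L_n$. Since $\mu\in\mathcal M$, we have $L(0)=L(\mu,f,E)$.

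Let $\mathcal G_n$ be the σ-algebra generated by $\phi$ and $\lfloor ny\rfloor$, and let $\mathbb E_n$ be the conditional expectation on it. Thus $\mathbb E_n$ averages over all $x$ and over a $y$-interval of length $1/n$. It commutes with $T$, and $\mathcal G_m\subset\mathcal G_n$ when $m$ divides $n$. Define the *local mean* and the *local oscillation* by

$$\bar X_n=\mathbb E_nX_n,\qquad o_n=\mathbb E_n|X_n-\bar X_n| .$$

On an atom of $\mathcal G_n$, write $y=(l+s)/n$ with $l\in\mathbb Z$ and $0\le s<1$. As a function of $(x,s)$, $X_n$ extends plurisubharmonically to $\mathbb D(0,8)^2$ with values in $[0,B]$. Lemmas 2.2 and 2.1(a) therefore give

$$\big(\mathbb E_n|X_n-\bar X_n|^p\big)^{1/p}\le C_p\,o_n^\sigma, \tag{3.1}$$

$$\mathbb E_n|X_n^\varepsilon-X_n^{\varepsilon'}|\le C|\varepsilon-\varepsilon'|^{1/2}. \tag{3.2}$$

**Lemma 3.1.** *Let $n=Km$, where $K=J^2$ is a square. Put*

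$$U=\frac1K\sum_{j<K}X_m\circ T^{jm},\qquad R=\mathbb E_n|U-\mathbb E_nU|,\qquad Z=\frac1K\sum_{j<K}o_m^\sigma\circ T^{jm}.$$

*Then*

$$o_n\le2\,\mathbb E_n(U-X_n)+R,\qquad \mathbb E_mR\le CK^{-1/4},\qquad R\le C_pK^{1/p}Z .$$

*Proof.* The first inequality follows from $U\ge X_n$.

For the second, fix an atom of $\mathcal G_m$ and write $y=(l+s)/m$. Then $U=K^{-1}\sum_jv_j(x+js,s)$, where each $v_j$ is 1-periodic in its first variable and satisfies the hypotheses of Lemma 2.2.

Divide $0\le s<1$ into $J$ equal intervals $I$. For $s\in I$, replace $v_j(\cdot,s)$ by $v_{j,I}=J\int_Iv_j(\cdot,s')\,ds'$. By Lemma 2.1(a) in the variable $s$, this changes $U$ by at most $CJ^{-1/2}$ in $L^1(dx\,ds)$.

Let $(x,s)$ be uniform on $\mathbb T\times I$. If $j\ne j'$ and $j\equiv j'\pmod J$, then $x+js$ and $x+j's$ are independent and uniform on $\mathbb T$. So the average of $v_{j,I}(x+js)$ over each residue class of $j$ has variance at most $B^2/J$.

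It follows that $\mathbb E_m|U-W|\le CJ^{-1/2}$ for a function $W$ that depends only on $I$ within the atom. This $W$ is $\mathcal G_n$-measurable, so $R\le2\mathbb E_n|U-W|$. The second inequality follows.

For the third, note that each atom of $\mathcal G_m$ consists of $K$ atoms of $\mathcal G_n$ of equal measure. Hence

$$R\le2\,\mathbb E_n|U-\mathbb E_mU|\le2K^{1/p}\big(\mathbb E_m|U-\mathbb E_mU|^p\big)^{1/p}.$$

Now apply Minkowski's inequality and (3.1). ∎

In particular $\mathbb Eo_n\le2(L_{n/K}-L_n)+CK^{-1/4}$. Therefore, for every $m$,

$$\lim_{j\to\infty}\mathbb E\,o_{2^jm}=0. \tag{3.3}$$

The next estimate controls the expected number of scales at which the oscillation is large.

**Proposition 3.2.** *Put $\beta=12+24/\sigma$ and*

$$\Delta_m=L_m-L+\sum_{j\ge0}2^{-j/\beta}\,\mathbb E\,o_{2^jm}.$$

*There is $t_0=t_0(B)\in(0,1)$ such that for all $m\ge1$ and $0<t\le t_0$,*

$$\sum_{j\ge0}\mathbb P(o_{2^jm}>t)\le Ct^{-2}\Delta_m .$$

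*Proof.* Given $t$, let $K$ be the power of $4$ in $[t^{-\beta},4t^{-\beta})$, and put $t'=t^{3/\sigma}\le t$. Let $n$ be a multiple of $K$, and apply Lemma 3.1 to $n=K\cdot(n/K)$ with $p=\beta$.

The lemma gives $R\le Ct^{-1}Z$. So, if $t_0$ is small, $R>t/2$ implies $Z>2t^3$. Since $Z$ is $\mathcal G_{n/K}$-measurable, the conditional Markov inequality gives

$$\mathbb P(R>t/2)\le Ct^{-1}K^{-1/4}\,\mathbb P(Z>2t^3).$$

The terms of $Z$ whose oscillation is at most $t'$ contribute at most $t^3$ in total. By Markov's inequality and stationarity,

$$\mathbb P(Z>2t^3)\le Ct^{-3}\,\mathbb P(o_{n/K}>t').$$

We have $K^{-1/4}\le t^{\beta/4}=t^3t'^2$. Thus $t^2\,\mathbb P(R>t/2)\le Ct\cdot t'^2\,\mathbb P(o_{n/K}>t')$. Decrease $t_0$ so that $Ct\le\frac12$. The first inequality of Lemma 3.1 then gives

$$t^2\,\mathbb P(o_n>t)\le4t\,(L_{n/K}-L_n)+\tfrac12t'^2\,\mathbb P(o_{n/K}>t'). \tag{3.4}$$

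Fix $j_1$ and let $F(t)=t^2\sum_{j\le j_1}\mathbb P(o_{2^jm}>t)$, which is bounded on $(0,t_0]$.

For the terms with $2^j\ge K$, use (3.4). The differences telescope and contribute at most $4t(\log_2K)(L_m-L)\le C(L_m-L)$.

For the terms with $2^j<K$, we have $t\le C2^{-j/\beta}$. Hence $t^2\,\mathbb P(o_{2^jm}>t)\le t\,\mathbb Eo_{2^jm}\le C2^{-j/\beta}\,\mathbb Eo_{2^jm}$.

Altogether $F(t)\le C\Delta_m+\frac12F(t')$, so $\sup F\le2C\Delta_m$. Let $j_1\to\infty$. ∎

We need two more lemmas, both proved by classical arguments. The first is a case of the superadditive maximal inequality [AK].

**Lemma 3.3.** *For $\gamma,t>0$ and $m\ge1$,*

$$\mathbb P\Big(\inf_{r\ge1}X_{rm}<\gamma-t\Big)\le t^{-1}\big(L_m-L+\mathbb E(\gamma-X_m)_+\big).$$

*Proof.* Put $h_r=\sum_{j<r}\max(X_m,\gamma)\circ T^{jm}-rX_{rm}$. This process is nonnegative and superadditive over $T^m$. It satisfies

$$h_r\ge r(\gamma-X_{rm}),\qquad \mathbb Eh_r\le r\big(L_m-L+\mathbb E(\gamma-X_m)_+\big).$$

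Let $F$ be the event that $h_r>tr$ for some $r\le r_0$. Working from left to right, cover the times $j<N$ at which $T^{jm}$ maps the given point into $F$ by disjoint intervals $[j,j+r)$ with $r\le r_0$ and $h_r\circ T^{jm}>tr$. This gives

$$h_{N+r_0}\ge t\sum_{j<N}1_F\circ T^{jm}.$$

Take expectations, divide by $N$, and let $N\to\infty$ and then $r_0\to\infty$. ∎

The second uses the convergence of singular directions, as in Ruelle's proof of Oseledets' theorem. Put $g_n=nX_n-(n-1)X_{n-1}\circ T$, with $g_1=X_1$.

**Lemma 3.4.** *For $\eta>0$ and $N\ge1$,*

$$|L-\mathbb Eg_N|\le2B\,\mathbb P\Big(\inf_{n\ge N}X_n<\eta\Big)+C_\eta e^{-2\eta N}.$$

*Proof.* We have $e^{-g_n}=\|M_nA_0^{-1}\|/\|M_n\|$, so $|g_n|\le B$.

Suppose that $X_n\ge\eta$ for all $n\ge N$. Let $s_n$ be a unit vector with $\|M_ns_n\|=\|M_n\|^{-1}$, and let $\Pi_n$ be the orthogonal projection onto $s_n^\perp$. Then

$$\|\Pi_{n+1}-\Pi_n\|=\|\Pi_{n+1}s_n\|\le\frac{\|M_{n+1}s_n\|}{\|M_{n+1}\|}\le e^{B-2\eta n},$$

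and

$$\big|e^{-g_n}-\|\Pi_nA_0^{-1}\|\big|\le e^{B}\|M_n\|^{-2}\le e^{B-2\eta n}.$$

Hence $|g_n-g_N|\le C_\eta e^{-2\eta N}$ for all $n\ge N$ on this event. So $|\mathbb Eg_n-\mathbb Eg_N|$ obeys the stated bound for all $n\ge N$. The Cesàro means of $\mathbb Eg_n$ are the numbers $L_n$, which tend to $L$. ∎

## 4. Proof of Theorem 3

Let $(\mu_k,f_k,E_k)\to(\mu,f,E)$. A superscript $k$, as in $L^k$ or $\mathbb P^k$, means that all quantities in the expression are formed from the $k$-th data. Expressions without it refer to the limit.

Since $c_q\ne0$, after discarding finitely many $k$ we can choose $\varepsilon_1>0$ such that

$$|E_k-f_k(x+i\varepsilon_1)|\ge3\qquad\text{for all real }x\text{ and all }k.$$

Choose one bound $B$ valid for all the data. Define the drop

$$D(\varepsilon)=L(\varepsilon)-\liminf_kL^k(\varepsilon).$$

For each $n$ we have $L^k(\varepsilon)\le L_n^k(\varepsilon)\to L_n(\varepsilon)$, so $\limsup_kL^k(\varepsilon)\le L(\varepsilon)$. Thus $0\le D\le B$, and we must prove $D(0)=0$.

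At height $\varepsilon_1$, the solution with $\psi_{-1}=0$ and $\psi_0=1$ satisfies $|\psi_{j+1}|\ge2|\psi_j|$. So $X_n\ge\log2$ everywhere, for all the data. Since $\mathbb E^kg_N\to\mathbb Eg_N$ for each $N$, Lemma 3.4 gives $D(\varepsilon_1)=0$.

**Proposition 4.1.** *Let $0\le\varepsilon_0\le\varepsilon_1$ and $\gamma>0$. Suppose that, for the limit data and each $\varepsilon\in[\varepsilon_0,\varepsilon_1]$, we have $\lim_nX_n^\varepsilon\ge\gamma$ almost surely. Then $D(\varepsilon_0)=0$.*

*Proof.* The limit in the hypothesis exists by Kingman's theorem. All heights below lie in $[\varepsilon_0,\varepsilon_1]$, and constants depend only on $B$ and $\gamma$.

Fix an integer $a_0\ge8B/\gamma$. For $N$ a power of two, let

$$\mathcal N=\{2^jaN:\ j\ge0,\ a_0\le a<2a_0\}.$$

Write $\operatorname{Lim}$ for $\limsup_{N\to\infty}\limsup_{k\to\infty}$.

For fixed $n$, the expectations of $X_n$, $o_n$ and $(\gamma-X_n)_+$ are $\mu$-integrals of functions jointly continuous in $(\phi,f,E)$. They therefore converge as $k\to\infty$. By (3.3), the hypothesis and dominated convergence, we have for each $a$

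$$\operatorname{Lim}\Delta^k_{aN}(\varepsilon)=D(\varepsilon),\qquad \operatorname{Lim}\mathbb E^k(\gamma-X^\varepsilon_{aN})_+=0. \tag{4.1}$$

*Step 1: the drop is controlled by large deviations.* Every $n\ge a_0N$ satisfies $n'\le n\le(1+1/a_0)n'$ for some $n'\in\mathcal N$. If $X_{n'}\ge\gamma/4$, then

$$nX_n\ge n'\gamma/4-Bn'/a_0\ge n\gamma/16 .$$

Apply Lemma 3.4 at the scale $a_0N$ with $\eta=\gamma/16$, both to the $k$-th data and to the limit. For the limit, the probability in that lemma tends to zero by hypothesis. Hence

$$D(\varepsilon)\le2B\operatorname{Lim}\mathbb P^k\big(\exists n\in\mathcal N:\ X^\varepsilon_n<\gamma/4\big). \tag{4.2}$$

*Step 2: large deviations at regular scales are controlled by the drop.* Let $0<\tau\le t_0$. At a given point of the probability space, call $n$ *regular at height $\varepsilon$* if $\bar X_n^\varepsilon\ge\gamma/2$ and $o_n^\varepsilon\le\tau$. This condition is $\mathcal G_n$-measurable. By (3.1) with $p=3/\sigma$,

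$$\mathbb P^k\big(n\text{ regular},\ X_n<\gamma/4\big)\le C\,\mathbb E^k\big[o_n^3\,1_{o_n\le\tau}\big]\le C\int_0^\tau t^2\,\mathbb P^k(o_n>t)\,dt .$$

By Proposition 3.2, the sum of these probabilities over $n\in\mathcal N$ is at most $C\tau\sum_a\Delta^k_{aN}$. With (4.1) and (4.2), this gives

$$D(\varepsilon)\le C_*\tau D(\varepsilon)+2B\operatorname{Lim}\mathbb P^k\big(\text{some }n\in\mathcal N\text{ is not regular at height }\varepsilon\big). \tag{4.3}$$

The constant $C_*$ does not depend on $\tau$ or $\varepsilon$. Fix $\tau\le t_0$ with $C_*\tau\le\frac12$.

*Step 3: zero drop at one height gives regularity at nearby heights.* By (3.2) there is $\varrho>0$, depending only on $B$ and $\gamma$, such that $|\varepsilon-\varepsilon'|\le\varrho$ implies

$$|\bar X_n^\varepsilon-\bar X_n^{\varepsilon'}|\le\gamma/4,\qquad |o_n^\varepsilon-o_n^{\varepsilon'}|\le\tau/2 \tag{4.4}$$

everywhere, for all $n$ and all the data.

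Suppose $D(\varepsilon)=0$. Proposition 3.2 and (4.1) give

$$\operatorname{Lim}\mathbb P^k\big(\exists n\in\mathcal N:\ o_n^\varepsilon>\tau/2\big)=0 .$$

Next put $Y_a=\sup_{r\ge1}(\gamma-X^\varepsilon_{raN})_+\le\gamma$. Lemma 3.3 and (4.1) give $\operatorname{Lim}\mathbb E^kY_a=0$. For $n=2^jaN$ we have $\bar X_n^\varepsilon\ge\gamma-\mathbb E_nY_a$. Doob's inequality for the filtration $(\mathcal G_{2^jaN})_j$ therefore gives

$$\operatorname{Lim}\mathbb P^k\big(\exists n\in\mathcal N:\ \bar X_n^\varepsilon<3\gamma/4\big)\le\frac4\gamma\sum_a\operatorname{Lim}\mathbb E^kY_a=0 .$$

Let $|\varepsilon'-\varepsilon|\le\varrho$. Outside these two events, (4.4) shows that every $n\in\mathcal N$ is regular at height $\varepsilon'$. So (4.3) at height $\varepsilon'$ reads $D(\varepsilon')\le\frac12D(\varepsilon')$, and $D(\varepsilon')=0$.

Starting from $\varepsilon_1$, finitely many such steps reach $\varepsilon_0$. ∎

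We now treat the two cases of Theorem 3.

**The measure $\mu$ is ergodic.** If $L(0)=0$, then $D(0)=0$ trivially. Otherwise put $\gamma=L(0)$. The function $L(\varepsilon)$, defined for all real $\varepsilon$, is convex by subharmonicity. It is even because $f$ and $E$ are real. Hence $L(\varepsilon)\ge\gamma$.

The sequence $(\phi_j+x+jy)_j$ has the ergodic law $\mu$, so $X_n^\varepsilon\to L(\varepsilon)$ almost surely. Proposition 4.1 applies with $\varepsilon_0=0$.

**The leading coefficient satisfies $|c_q|\ge1$.** With $z=e^{2\pi i(x+i\varepsilon)}$, the matrix $z^{qn}M_n$ is a polynomial in $z$ whose norm at $z=0$ is $|c_q|^n$. Subharmonicity gives Herman's bound

$$\bar X_n^\varepsilon\ge\log|c_q|+2\pi q\varepsilon. \tag{4.5}$$

By (3.3), $X_n-\bar X_n\to0$ in $L^1$ along powers of two. Hence $\lim_nX_n^\varepsilon\ge2\pi\varepsilon$ almost surely. Proposition 4.1 gives $D(\varepsilon_0)=0$ for every $\varepsilon_0\in(0,\varepsilon_1]$. By (3.2) the function $D$ is continuous, so $D(0)=0$. ∎

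## 5. Proof of Theorem 1

In (1.1), the map $\omega\mapsto(\phi_0,\dots,\phi_{d-1})$ is an affine automorphism of $\mathbb T^d$. So any $d$ consecutive phases are independent and uniform.

Consequently, if $d_k\to\infty$ and the $\alpha_k$ are arbitrary, then $\mu_{d_k,\alpha_k}$ converges to Haar measure on $\mathbb T^{\mathbb Z}$. Haar measure is ergodic and belongs to $\mathcal M$. By Theorem 3, the function $L_\infty$ is continuous, and

$$L_{d,\alpha}(\lambda f,E)\to L_\infty(\lambda f,E)\qquad(d\to\infty),$$

uniformly in $\alpha$ and in $(\lambda,E)$ in compact subsets of $(0,\infty)\times\mathbb R$. By Furstenberg's theorem [F], a bounded nonconstant i.i.d. potential has positive exponent at every energy. So the limit is bounded below by a positive constant on each such compact set.

It remains to treat large $\lambda$ and large $|E|$. For $\lambda\ge2/|c_q|$, (4.5) gives the lower bound $\log2$. For $|E|\ge\lambda\|f\|_\infty+3$, all the exponents lie between

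$$\log(|E|-\lambda\|f\|_\infty-1)\quad\text{and}\quad\log(|E|+\lambda\|f\|_\infty+1). \tag{5.1}$$

Both assertions follow. ∎

## 6. Proof of Theorem 2

**Proposition 6.1.** *For every real $E$, $L_{2,1/2}(f_1,E)>0$.*

*Proof.* The phases are $\phi_j=x+jy+\frac12\binom j2$. For fixed $y$, the two-step transfer matrix is a cocycle over the rotation $x\mapsto x+2y+\frac12$. Let $\ell_y(\varepsilon)$ be the exponent per site at height $\varepsilon$, averaged over $x$. Then

$$L_{2,1/2}(f_1,E)=\int_0^1\ell_y(0)\,dy .$$

The function $\ell_y(\varepsilon)-2\pi\varepsilon$ is convex and bounded above on $[0,\infty)$, hence nonincreasing. It therefore suffices to find $\varepsilon\ge0$ such that $\ell_y(\varepsilon)>2\pi\varepsilon$ for all $y$ in some interval.

*Reduction to a quadratic polynomial.* We use the two values

$$(y_0,p)=(\tfrac1{12},3)\qquad\text{and}\qquad(y_0,p)=(\tfrac16,6).$$

In both cases the rotation has order $p$, and the potential has period $2p$. The trace of $M_{2p}$ is a $1/p$-periodic trigonometric polynomial in $x$ of degree $2p$. It is invariant under $x\mapsto-y_0-x$, because this substitution reverses the potential. Since $\phi_j+\phi_{1-j}=2x+y_0$ in $\mathbb T$, its top term is $e^{2\pi ip(2x+y_0)}$. Hence

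$$\operatorname{tr}M_{2p}=Q(w)=w^2+bw+c,\qquad w=2\cos\big(\pi p(2x+y_0)\big),$$

with $b$ and $c$ real.

Let $G(\zeta)=\int\log|\zeta-u|\,d\nu(u)$, where $\nu$ is the arcsine law on $[-2,2]$. This is the Green function of $[-2,2]$. It is also the logarithm of the spectral radius of an $SL_2(\mathbb C)$ matrix with trace $\zeta$.

At height $\varepsilon$, the point $w$ runs over the ellipse $\{G=2\pi p\varepsilon\}$ with foci $\pm2$. For $\varepsilon=0$ this ellipse is $[-2,2]$. Let $w_\pm(u)$ be the roots of $Q(w)=u$. Jensen's formula gives

$$2p\,\ell_{y_0}(\varepsilon)=\int_0^1 G\big(Q(w(x+i\varepsilon))\big)\,dx=\int\sum_\pm\max\{2\pi p\varepsilon,\ G(w_\pm(u))\}\,d\nu(u).$$

Suppose that one of these ellipses has the following property.

> $(*)$ For every $u\in[-2,2]$, neither root $w_\pm(u)$ lies on the ellipse, and at least one lies outside it.

Then $\ell_{y_0}(\varepsilon)>2\pi\varepsilon$. Moreover, $M_{2p}(x+i\varepsilon)$ has no eigenvalue of modulus one for any real $x$. It is thus a uniformly hyperbolic cocycle over the identity rotation. Its invariant cone fields persist under small changes of the matrix and of the rotation, so $\ell_y(\varepsilon)$ is continuous at $y_0$. Therefore $(*)$ suffices.

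*Two criteria for $(*)$.* First, $(*)$ holds with $\varepsilon=0$ if $Q>2$ on $[-2,2]$.

Second, $(*)$ holds for some ellipse if $|b|>8$. To see this, replace $w$ by $-w$ if necessary and write $Q=(w-w_0)^2-\kappa$ with $w_0>4$. If $\kappa\le2$, the first criterion applies. If $\kappa>2$, the roots fill the two real intervals

$$w_0\pm\big[\sqrt{\kappa-2},\ \sqrt{\kappa+2}\,\big].$$

Take the ellipse whose semi-major axis is slightly less than $w_0+\sqrt{\kappa-2}$. The right interval lies outside it. The left interval lies inside it, because $\sqrt{\kappa+2}\le\sqrt{\kappa-2}+2$.

*The computation.* Put $t=E^2$. For $y_0=\frac1{12}$, multiplying the six matrices gives

$$Q(w)=w^2-\sqrt2\,E^3w+t^3-12t^2+30t-16. \tag{6.1}$$

For $y_0=\frac16$, the values $w=2$ and $w=-2$ are attained at $x=-\frac1{12}$ and $x=-\frac16$. The corresponding periods of the potential are

$$\sqrt3\,(1,1,0,1,-1,0,-1,-1,0,-1,1,0)\quad\text{and}\quad(1,2,-1,1,-2,-1,-1,-2,1,-1,2,1).$$

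Their traces are

$$Q(2)=2+(t^3-10t^2+24t-12)^2-4t(t^2-7t+6)^2,$$

$$Q(-2)=2+(t^3-10t^2+16t+8)^2-4t(t^2-9t+16)^2 .$$

Thus, for $y_0=\frac16$,

$$b=\tfrac14\big(Q(2)-Q(-2)\big)=2t^3-24t^2+12t+20. \tag{6.2}$$

These formulas cover all energies.

* *For $t\in[0,1]\cup[\frac32,4]$.* The polynomial (6.2) is concave on $[0,4]$. It equals $20$, $10$ and $-\frac{37}4$ at $t=0$, $1$ and $\frac32$. Hence $|b|>8$.
* *For $t\in[1,\frac32]$.* The minimum of (6.1) over real $w$ is $\frac12t^3-12t^2+30t-16$. This is concave on the interval, with endpoint values $\frac52$ and $\frac{59}{16}$. Hence $Q>2$ on $\mathbb R$.
* *For $t\ge4$.* In (6.1) we have $|b|=\sqrt{2t^3}>8$. ∎

*Proof of Theorem 2.* Suppose that $L_{d,\alpha_d}(f_1,E)>0$ for all $E$. The function $f_1$ has $c_1=1$. So Theorem 3 gives continuity at $(\mu_{d,\alpha_d},f_1,E)$, although this measure is not ergodic.

By compactness, there is a positive lower bound for $|E|\le10$ and $(\alpha,\lambda)$ in a neighbourhood of $(\alpha_d,1)$. Larger $|E|$ are covered by (5.1), and larger $\lambda$ by (4.5). This is the conclusion of the theorem in dimension $d$.

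For $d=2$ the supposition is Proposition 6.1. For $d\ge3$, formula (1.1) gives

$$L_{d,0}(f_1,E)=\int_0^1L_{d-1,\alpha}(f_1,E)\,d\alpha,$$

which is positive by induction. ∎

## 7. Proof of Theorem 4

Continuity follows by dominated convergence, from Theorem 3 if $r\ge2$ and from [BJ] if $r=1$. The last sentence of Theorem 4 follows from Theorems 1 and 2.

The assertion about measure zero is independent of the preceding sections. It uses the comparison with almost Mathieu operators from [B1, LS], together with three known results.

1. An ergodic operator is almost surely reflectionless on the zero set of its Lyapunov exponent (Kotani; see [Si]).
2. Being reflectionless on a set $\mathcal Z$ is preserved under uniformly bounded pointwise limits of potentials. It implies that almost every point of $\mathcal Z$ lies in the spectrum [R].
3. For $0<\lambda<1$ and irrational frequency, every gap of the almost Mathieu operator allowed by gap labelling is open [AYZ].

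Suppose that $\mathcal L_r(\lambda,\cdot)$ vanishes on a set $\mathcal Z$ of positive measure. By Fubini's theorem and result 1, the operator with phases (1.1), $d=r$, is reflectionless on $\mathcal Z$ for almost every $(\alpha,\omega)$. By result 2, this holds for every $(\alpha,\omega)$. In particular, every density point of $\mathcal Z$ lies in the spectrum of every potential $2\lambda\cos2\pi(x+ny)$.

If $\lambda\ge1$, the constant potentials $\pm2\lambda$ already give a contradiction. So let $\lambda<1$.

Let $N(E,y)$ be the integrated density of states of $2\lambda\cos2\pi(x+ny)$, averaged over $x$. It is jointly continuous, and $N(-E,y)=1-N(E,y)$. The support $\Sigma_y$ of $dN(\cdot,y)$ is the union over $x$ of the spectra. It suffices to show that $\bigcap_y\Sigma_y$ is countable.

For each rational $y$, at most two points of $\Sigma_y$ satisfy $N(E,y)=y$. If the intersection were uncountable, by symmetry it would contain some $E<0$ with $N(E,y)\ne y$ for all rational $y$. Define subsets of $[0,\frac12]$ by

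$$Y_+=\{y:\ N(E',y)\ge y\text{ for some }E'<E\},$$

$$Y_-=\{y:\ N(E',y)\le y\text{ for some }E'>E\}.$$

They are disjoint, because $E\in\Sigma_y$ for every $y$. Also $0\in Y_+$ and $\frac12\in Y_-$.

We claim that every $y\in[0,\frac12]$ is interior to one of these sets. If $N(E,y)\ne y$, this follows from continuity.

If $N(E,y)=y$, then $y$ is irrational. By result 3 there is $E'\notin\Sigma_y$ with $N(E',y)=y$, and necessarily $E'\neq E$. Uniform hyperbolicity and the integer gap labels persist under small changes of the frequency. So $N(E',y')=y'$ for all $y'$ near $y$, which proves the claim.

The claim contradicts the connectedness of $[0,\frac12]$. ∎
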